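\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HS}{\mathcal{HS}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\db}{\,\bar d}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Phase mixing for the nonlinear Hartree equation\\ of infinite rank with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing Hartree equation in dimensions $d\ge3$ around decreasing translation-invariant equilibria. For localized perturbations of arbitrary size that keep the state nonnegative, we prove that the $n$-th derivatives of the density decay at the optimal rate $t^{-d-n}$, uniformly on bounded sets of data. This holds under an explicit bound on the coupling, and at any coupling for nonnegative interactions of sufficiently long range. In general, convergence to a nonzero stationary potential is the only obstruction. We show that it does occur: every thermal equilibrium has a smooth defocusing interaction for which it is linearly stable and large data phase mixing fails.
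\end{abstract}

\section{Introduction}
The mean-field evolution of a quantum gas filling $\RR^d$, $d\ge3$, is governed by the Hartree equation
\[
i\partial_t\Gamma=[-\Delta+w\star\rho_\Gamma,\Gamma].
\]
Here $\Gamma(t)$ is a bounded nonnegative operator on $L^2(\RR^d)$, $\rho_\Gamma(t,x)=\Gamma(t,x,x)$ is its density, and $w$ is the pair interaction. Fourier multipliers $f=f(-\Delta)$ are steady states of constant density. Writing $\Gamma=f+\gamma$ leads to
\begin{equation}\label{Hartree}
i\partial_t\gamma=[-\Delta+V,\,f+\gamma],\qquad V=w\star\rho_\gamma,\qquad \gamma_{\vert t=0}=\gamma_0 .
\end{equation}

Lewin and Sabin \cite{LS1} constructed large global solutions of \eqref{Hartree} around thermal equilibria for $d\le3$ in the defocusing case $\widehat w\ge0$. Scattering was proved in \cite{LS2} for $d=2$ and in \cite{CHP,CdS,Ha} in higher dimensions. Borie, Hadama and Sabin \cite{BHS} reached the critical regularity for all $d\ge3$. You \cite{You} obtained the \emph{phase mixing} estimates
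\[
\|\partial_x^n\rho_\gamma(t)\|_{L^\infty}\lesssim\jb t^{-d-n},
\]
whose rate is that of the free flow. Smith \cite{Sm} proved such estimates uniformly in the Planck constant, and Nguyen and You \cite{NY} treated the equation with an exchange term. All these decay results require $\gamma_0$ to be small. The removal of smallness is discussed in \cite[Section~2]{LS2}, and large data scattering in the defocusing case is stated as an expectation in \cite{CdS}.

In this paper we remove the smallness assumption from the main theorem of \cite{You} for decreasing equilibria, under conditions on $(f,w)$ that do not involve the data. We also show that linear stability and $\widehat w\ge0$ are not enough by themselves.

\subsection{Equilibria and interaction potentials}
Fix an integer $N\ge d+1$. Our standing hypotheses are the following.
\begin{itemize}
\item[\textbf{(H1)}] $f>0$ and $f'<0$ on $[0,\infty)$.
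\item[\textbf{(H2)}] $f\in C^{N+3}$ and $|f^{(n)}(e)|\lesssim\jb e^{-d-1-n}$ for $0\le n\le N+3$.
\item[\textbf{(H3)}] $w\in L^1(\RR^d)$ is real and even, and $0\le\widehat w(k)\lesssim\jb k^{1-d}$.
\end{itemize}
They cover the Fermi--Dirac and Boltzmann gases at positive temperature, the Bose gas with negative chemical potential, and the screened Coulomb interaction in $\RR^3$. With $\bar dp=(2\pi)^{-d}dp$, put
\[
\rho_f=\int f(|p|^2)\db p,\qquad \kappa_f=\int\frac{f(|p|^2)}{|p|^2}\db p .
\]

\subsection{Main results}
We measure the data in the norm of \cite{You}. With $m=\lfloor d/2\rfloor+1$ and $\operatorname{ad}_xA=[x,A]$, let
\[
\varepsilon=\sum_{|\alpha|\le N}\big\|\jb x^m\jb\nabla^{N+m}\operatorname{ad}_x^\alpha(\gamma_0)\jb\nabla^{N+m}\jb x^m\big\|_{\HS},
\qquad
\cD_M=\{\gamma_0=\gamma_0^*:\ f+\gamma_0\ge0,\ \varepsilon\le M\}.
\]
Solutions satisfy Duhamel's formula and are continuous in a space $\cX\subset\HS$ of operators with a density, defined in Section~\ref{sec:X}. We call $W$ a \emph{stationary potential} if $W=w\star\rho_{\bar\gamma}$ for some $\bar\gamma\in\cX$ such that $f+\bar\gamma$ is nonnegative and commutes with $-\Delta+W$.

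\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)} and that zero is the only stationary potential. The latter holds in each of the following cases:
\begin{itemize}
\item[\textup{(S1)}] $\kappa_f\|\widehat w\|_{L^\infty}<1$;
\item[\textup{(S2)}] $w\ge0$, $\widehat w(0)\le A$ and $\sup_k|k|^2\widehat w(k)\le\eta_0$, where $A>0$ is arbitrary and $\eta_0=\eta_0(f,A)>0$.
\end{itemize}
Then for every $M>0$ there is $C_M$ with the following property. For each $\gamma_0\in\cD_M$, equation \eqref{Hartree} has a unique global solution, and for $t\ge0$ and $0\le n\le N-d-1$,
\begin{equation}\label{est:main}
|\widehat\rho_\gamma(t,k)|\le C_M\,\varepsilon\jb{k,kt}^{-N},\qquad
\|\partial_x^n\rho_\gamma(t)\|_{L^\infty}\le C_M\,\varepsilon\jb t^{-d-n}.
\end{equation}
Moreover, for some $\gamma_\infty\in\HS$,
\begin{equation}\label{est:scat}
\|e^{-it\Delta}\gamma(t)e^{it\Delta}-\gamma_\infty\|_{\HS}\le C_M\,\varepsilon\jb t^{-d/2}.
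\end{equation}
\end{theorem}

These are the conclusions of \cite[Theorem~1.1]{You} with $\varepsilon$ arbitrary. For the Boltzmann gas at temperature $T$, (S1) reads $\rho_f\|\widehat w\|_{L^\infty}<(d-2)T/2$. Condition (S2) allows any strength: if $w\ge0$ satisfies (H3), then $\hbar^dw(\hbar x)$ satisfies (S2) for all small $\hbar$. After rescaling, this is the semiclassical Hartree equation with interaction $w$.

The next two theorems describe what happens for a general defocusing interaction.

\begin{theorem}\label{thm:limits}
Assume only \textup{(H1)--(H3)}, and let $\gamma_0\in\cD_M$. Then \eqref{Hartree} has a unique global solution. For any $t_n\to\infty$ and $x_n\in\RR^d$, a subsequence of $V(t+t_n,x+x_n)$ converges, locally uniformly in $(t,x)$, to a stationary potential $W(x)$. The estimates \eqref{est:main}--\eqref{est:scat} hold with some constant if and only if all these limits vanish. The data for which they hold form a subset of $\cD_M$ that is open for the norm of $\cX$ and contains $0$.
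\end{theorem}

\begin{theorem}\label{thm:counter}
Let $d\ge3$ and let $f$ be a Schwartz function on $[0,\infty)$ satisfying \textup{(H1)}. There are a radial $w$ with $0\le\widehat w\in C_c^\infty(\RR^d)$ and an operator $\gamma_0$ with Schwartz kernel, $0\le f+\gamma_0\le f(0)$, such that $\gamma(t)\equiv\gamma_0$ solves \eqref{Hartree} and $w\star\rho_{\gamma_0}\ne0$.
\end{theorem}

The pair $(f,w)$ in Theorem~\ref{thm:counter} is linearly stable by Proposition~\ref{prop:Green}, and its small perturbations mix by Theorem~\ref{thm:limits}.

Our results do not cover everything that \cite{You} allows for small data. We exclude the delta interaction and nonmonotone or compactly supported $f$, and we ask for more regularity and decay of $f$. The constant $C_M$ is obtained by compactness and is not explicit. Finally, the symbol $\widehat w$ in Theorem~\ref{thm:counter} is not monotone. We do not know whether the conditions $w\ge0$ and $\widehat w'\le0$ of \cite{You} exclude nonzero stationary potentials at every coupling.

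\subsection{Outline of the paper}
Sections~\ref{sec:free} and~\ref{sec:linear} treat the free and the linearized flows. In Section~\ref{sec:nonlinear} we bound large solutions uniformly in time and show that a potential which stays small in $L^\infty$ decays at the optimal rate. The uniform bound builds on the relative energy method of \cite{FLLS,LS1} and on the plane wave viewpoint of \cite{CdS}. The weighted Fourier estimates adapt \cite{BMM,Sm,You}.

In Section~\ref{sec:limits} we study large time limits modulo translations, in the spirit of \cite{Tao}. Such a limit exchanges no energy with the background, so its scattering operator commutes with $-\Delta$. A version of the high-velocity method of Enss and Weder \cite{EW,We} then shows that its potential is independent of time. Theorem~\ref{thm:counter} is proved in Appendix~\ref{sec:counter}.

\subsection{Notations}
We write $\jb{k,\eta}=(1+|k|^2+|\eta|^2)^{1/2}$, $\widehat u(k)=\int e^{-ik\cdot x}u\,dx$ and $e_p(x)=e^{ip\cdot x}$. The inner product $(u,v)$ of $L^2$ is antilinear in $u$. We set $H_0=-\Delta$, $P_E=\one(H_0\le E)$ and $P_E^\perp=1-P_E$. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$. The density of $A$ is $\rho_A$ or $\rho[A]$, and $\rho=\rho_\gamma$ along a solution. Implicit constants may depend on $d,N,f,w,M$.

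\section{Free Hartree dynamics}\label{sec:free}
\subsection{Operators with a density}\label{sec:X}
Let $\sigma=(d+1)/2$. Then $\sigma\ge2$, $\sigma>d/2$, and convolution with $w$ maps $H^{2-\sigma}$ to $H^\sigma$. Let $\cX$ be the Banach space of operators
\[
A=\jb\nabla^{-\sigma}A_1+A_2\jb\nabla^{-\sigma}+\jb\nabla^{-2}A_3+A_4\jb\nabla^{-2},
\]
normed by the infimum of $\|A_1\|_{\HS}+\|A_2\|_{\HS}+\|A_3\|_{\tr}+\|A_4\|_{\tr}$. The Sobolev product rule gives
\begin{equation}\label{est:h}
\|h\jb\nabla^{1/4-\sigma}\|_{\HS}+\|h\jb\nabla^{1/4-2}\|\lesssim\|h\|_{H^{\sigma-2}} .
\end{equation}
By cyclicity of the trace, the formula $\int h\rho_A=\lim_{E\to\infty}\Tr(P_EhA)=\lim_{E\to\infty}\Tr(P_EhP_EA)$ therefore defines a bounded map $A\mapsto\rho_A$ from $\cX$ to $H^{2-\sigma}$.

\begin{lemma}\label{lem:X}
\textup{(a)} The free flow $A\mapsto e^{-itH_0}Ae^{itH_0}$ is a strongly continuous group of isometries of $\cX$, and
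\[
\|VA\|_\cX+\|AV\|_\cX\lesssim\|V\|_{H^\sigma}\|A\|_\cX,\qquad \|Vf\|_\cX+\|fV\|_\cX\lesssim\|V\|_{L^2}.
\]
\textup{(b)} With $\theta=1/(2d+1)$, we have $\|\rho_A\|_{H^{2-\sigma}}\lesssim\|A\|_{\HS}^\theta\|A\|_\cX^{1-\theta}$. If $f+A\ge0$, then $\rho_A\ge-\rho_f$.

\noindent\textup{(c)} If $\|A_n\|_\cX\le C$ and $A_n\to A$ in the weak operator topology, then $\|A\|_\cX\le C$ and $\rho_{A_n}\rightharpoonup\rho_A$ in $H^{2-\sigma}$.
\end{lemma}
\begin{proof}
Part (a) holds because multiplication by $V\in H^\sigma$ is bounded on $L^2$, $H^2$ and $H^\sigma$, and $\jb p^\sigma f(|p|^2)\in L^2$.

For (b), write $A=P_EA+P_E^\perp AP_E+P_E^\perp AP_E^\perp$ with $E\ge1$. By \eqref{est:h},
$\|\rho_A\|_{H^{2-\sigma}}\lesssim E^{d/4}\|A\|_{\HS}+E^{-1/8}\|A\|_\cX$, and we optimize in $E$. The lower bound follows from $\Tr(P_EhP_E(f+A))\ge0$ for Schwartz $h\ge0$.

For (c), take weak-$*$ limits of the four components along subsequences. For Schwartz $h$, the operator $h\jb\nabla^{-\sigma}$ is Hilbert--Schmidt and $h\jb\nabla^{-2}$ is compact, so the traces converge.
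\end{proof}

By Lemma~\ref{lem:X}, Picard iteration gives for each self-adjoint $\gamma_0\in\cX$ a unique maximal solution of
\begin{equation}\label{Duhamel}
\gamma(t)=e^{-itH_0}\gamma_0e^{itH_0}-i\int_0^te^{-i(t-s)H_0}[V(s),f+\gamma(s)]e^{i(t-s)H_0}\,ds .
\end{equation}
It is self-adjoint, depends continuously on $\gamma_0$, and continues as long as it is bounded in $\cX$. Let $U(t,s)$ be the unitary propagator of $H_0+V(t)$, which preserves $H^2$. Uniqueness for the linear equation gives
\[
\Gamma(t):=f+\gamma(t)=U(t,0)\Gamma_0U(0,t),\qquad\Gamma_0=f+\gamma_0 .
\]

\subsection{Decay estimates}
If $\widetilde A$ is the kernel of $A\in\cX$ after conjugation by the unitary Fourier transform, put
\[
g_A(k,\eta)=\int\widetilde A(p+\tfrac k2,p-\tfrac k2)e^{-2i\eta\cdot p}\,dp,\qquad
\|g\|_N=\operatorname*{ess\,sup}_k\sup_\eta\jb{k,\eta}^N|g(k,\eta)| .
\]
By Cauchy--Schwarz, the integral of the absolute value belongs to $L^2_k+L^\infty_k$. We have $\widehat\rho_A(k)=g_A(k,0)$, and the free flow sends $g_A$ to $g_A(k,\eta+kt)$. For trace class operators, $g_A=\Tr(Ae^{-ik\cdot x-2\eta\cdot\nabla})$.

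\begin{lemma}\label{lem:data}
The set $\cD_M$ is compact in $\cX$. If $\gamma_0\in\cD_M$ has singular values $s_j$, then
\[
\|g_{\gamma_0}\|_N+\|\jb\nabla^N\gamma_0\jb\nabla^N\|_{\tr}+\|\gamma_0\|_{L^\infty\to L^2}+\Big(\sum_js_j^{2/3}\Big)^{3/2}\lesssim\varepsilon .
\]
In particular, the free density $\rho^0(t)=\rho[e^{-itH_0}\gamma_0e^{itH_0}]$ obeys $|\widehat\rho^{\,0}(t,k)|\lesssim\varepsilon\jb{k,kt}^{-N}$.
\end{lemma}
\begin{proof}
With $a=\jb\nabla^{-m}\jb x^{-m}\in\HS$, we have $\operatorname{ad}_x^\alpha\gamma_0=\jb\nabla^{-N}aK_\alpha a^*\jb\nabla^{-N}$ and $\|K_\alpha\|_{\HS}\le\varepsilon$. The last three bounds follow from H\"older's inequality for Schatten classes and $\jb x^{-m}\in L^2$. Also $|k^\beta\eta^\alpha g_{\gamma_0}|\lesssim\|\operatorname{ad}_\nabla^\beta\operatorname{ad}_x^\alpha\gamma_0\|_{\tr}\lesssim\varepsilon$ for $|\alpha|,|\beta|\le N$. Weak convergence of the $K_\alpha$ preserves the conditions defining $\cD_M$ and makes $aK_0a^*$ converge in trace norm. This gives compactness.
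\end{proof}

The next estimate needs no spatial localization of $A$. This is what makes it useful for large solutions.

\begin{lemma}\label{lem:disp}
Let $d<r\le\infty$, $\frac1q=\frac12+\frac1r$, $V\in H^\sigma$ and $A\in\cX$. For $t>0$,
\[
\|\rho[e^{-itH_0}VAe^{itH_0}]\|_{L^q}\lesssim t^{-\frac d2+\frac dr}\|V\|_{L^2}\|\jb\nabla A\|_{\HS}.
\]
\end{lemma}
\begin{proof}
Let $Q_j$ project onto $2^j\le\jb p<2^{j+1}$, and put $B_j=e^{-itH_0}VQ_j$. The kernel of $e^{-itH_0}$ has modulus $(4\pi t)^{-d/2}$. Hence $b_j(x)=\|B_j(x,\cdot)\|_{L^2}$ satisfies
\[
\|b_j\|_{L^\infty}\lesssim t^{-d/2}\|V\|_{L^2},\qquad\|b_j\|_{L^2}=\|B_j\|_{\HS}\lesssim2^{jd/2}\|V\|_{L^2}.
\]
By Cauchy--Schwarz and H\"older,
\[
\|\rho[B_jQ_jAe^{itH_0}]\|_{L^q}\le\|b_j\|_{L^r}\|Q_jA\|_{\HS}\lesssim t^{-\frac d2+\frac dr}2^{j(\frac dr-1)}\|V\|_{L^2}\|\jb\nabla A\|_{\HS}.
\]
Sum over $j$. The sum is the required density by Lemma~\ref{lem:X}(b).
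\end{proof}

\section{Linear estimates}\label{sec:linear}
\subsection{The equation for the density}
Let $\Phi(\eta)=\int f(|p|^2)e^{-2i\eta\cdot p}\db p$, so that $|\Phi(\eta)|\lesssim\jb\eta^{-N-3}$ by (H2). Let $\mu(t)=e^{itH_0}\gamma(t)e^{-itH_0}$ be the profile and $g(t)=g_{\mu(t)}$. Then $\widehat\rho(t,k)=g(t,k,kt)$. Since $g_{[e_\ell,A]}(k,\eta)=-2i\sin(\ell\cdot\eta)g_A(k-\ell,\eta)$, equation \eqref{Duhamel} becomes
\begin{equation}\label{eq:g}
g(t)=g(0)+\mathcal R^L(t)+\mathcal R^{NL}(t),
\end{equation}
where
\begin{align*}
\mathcal R^L(t,k,\eta)&=-2\int_0^t\widehat V(s,k)\sin(k\cdot(\eta-ks))\,\Phi(\eta-ks)\,ds,\\
\mathcal R^{NL}(t,k,\eta)&=-2\int_0^t\!\!\int\widehat V(s,\ell)\sin(\ell\cdot(\eta-ks))\,g(s,k-\ell,\eta-\ell s)\db\ell\,ds .
\end{align*}
Setting $\eta=kt$ gives the Volterra equation
\begin{equation}\label{eq:Volterra}
\widehat\rho(\cdot,k)+L_k*_t\widehat\rho(\cdot,k)=\widehat S(\cdot,k),\qquad L_k(t)=2\widehat w(k)\sin(t|k|^2)\Phi(kt).
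\end{equation}
The source is $\widehat S(t,k)=(g(0)+\mathcal R^{NL}(t))(k,kt)$. Equivalently,
\begin{equation}\label{eq:S}
S(t)=\rho^0(t)+\int_0^tS_s(t-s)\,ds,\qquad S_s(\tau)=-i\rho\big[e^{-i\tau H_0}[V(s),\gamma(s)]e^{i\tau H_0}\big].
\end{equation}

\subsection{Green function in Fourier space}
The following is a variant of the Green function bound in \cite{You}. As there and in \cite{LS2}, stability comes from the sign of the imaginary part of the dispersion function.

\begin{proposition}\label{prop:Green}
The solution of \eqref{eq:Volterra} is $\widehat\rho=\widehat S+G_k*_t\widehat S$, where, uniformly in $k$,
\[
\int_0^\infty\jb{kt}^N|G_k(t)|\,dt\lesssim1,\qquad|G_k(t)|\lesssim\min(1,|k|)\jb{kt}^{-N}.
\]
\end{proposition}
\begin{proof}
The marginal $\varphi(u)=(2\pi)^{-d}\int_{\RR^{d-1}}f(u^2+|v|^2)\,dv$ is even, and $\varphi'(u)<0$ for $u>0$. With $c=\widehat w(k)$ and $\kappa=|k|$, we have $L_k(t)=\kappa\mathcal L_{c,\kappa}(\kappa t)$, where
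\[
\mathcal L_{c,\kappa}(s)=2c\,\frac{\sin\kappa s}\kappa\,\widehat\varphi(2s)=c\int_0^\infty a_\kappa(u)\sin(2us)\,du,\qquad
a_\kappa(u)=2\,\frac{\varphi(u-\frac\kappa2)-\varphi(u+\frac\kappa2)}\kappa .
\]
We include $\kappa=0$, with $a_0=-2\varphi'$, and $\kappa=\infty$, with $\mathcal L=0$. Note that $a_\kappa(u)>0$ for $u>0$ and finite $\kappa$. Since $|\mathcal L_{c,\kappa}(s)|\lesssim\jb\kappa^{-1}\jb s^{-N-2}$, these kernels, for $0\le c\le\|\widehat w\|_{L^\infty}$, form a compact subset of the convolution algebra $L^1(\RR_+,(1+s)^Nds)$.

By the Paley--Wiener--Gelfand theorem \cite[Chapter~2]{GLS}, $\delta_0+\mathcal L$ has an inverse $\delta_0+\mathcal G$ with $\mathcal G$ in this algebra, provided that $D(\lambda)=1+\int_0^\infty e^{-\lambda s}\mathcal L(s)\,ds$ has no zero in $\Re\lambda\ge0$. Let $c>0$ and $\kappa<\infty$. For $\Re\lambda>0$,
\[
D(\lambda)=1+c\int_0^\infty\frac{2u\,a_\kappa(u)}{\lambda^2+4u^2}\,du .
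\]
This is nonreal for nonreal $\lambda$, and at least $1$ for $\lambda>0$. Hence also $D(0)\ge1$. For $\tau\ne0$, Fourier inversion gives $|\Im D(i\tau)|=\frac\pi4c\,a_\kappa(|\tau|/2)>0$.

Inversion is continuous, so the kernels $\mathcal G$ are bounded in the algebra. The identity $\mathcal G=-\mathcal L-\mathcal L*\mathcal G$ then gives $|\mathcal G(s)|\lesssim\jb\kappa^{-1}\jb s^{-N}$. Take $G_k(t)=\kappa\mathcal G(\kappa t)$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}
Throughout this section $\gamma_0\in\cD_M$, and we write $v(t)=\|V(t)\|_{H^\sigma}$.

\subsection{Uniform bounds}
\begin{proposition}\label{prop:bound}
The solution is global, and for all $t,s\ge0$,
\[
\|\gamma(t)\|_\cX+\|\jb\nabla\gamma(t)\|_{\HS}+v(t)\lesssim1,\qquad\|V(t)-V(s)\|_{H^\sigma}\lesssim|t-s|^{\theta/2}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the energy identity.} Write $U=U(t,0)$, $X=U-e^{-itH_0}$ and
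\[
z_p(t)=-i\int_0^tU(t,s)V(s)e^{-is|p|^2}e_p\,ds,\qquad\text{so that}\qquad Xu=\int z_p\,\widehat u(p)\db p .
\]
Then $z_p\in C_tH^2\cap C_t^1L^2$ and $\|z_p\|_{H^2}\le C(t)\jb p^2$. Let $\nu$ be the image of the measure $|\widehat z_p(q)|^2\db q\db p$ under $(q,p)\mapsto(e,e')=(|q|^2,|p|^2)$.

The operator $e^{itH_0}X=e^{itH_0}U-1$ is normal, so $\|XP_E\|_{\HS}=\|P_EX\|_{\HS}<\infty$. Thus $\nu(e'\le E<e)=\nu(e\le E<e')$. Since $f$ decreases, it follows that
\begin{equation}\label{def:J}
J(E):=\int f(e')(\one_{e>E}-\one_{e'>E})\,d\nu=\int|f(e')-f(E)|\,|\one_{e>E}-\one_{e'>E}|\,d\nu .
\end{equation}
By Fubini's theorem, $\int_0^\infty J(E)\,dE=\int f(|p|^2)\,(z_p,(H_0-|p|^2)z_p)\db p$.

The function $\psi_p=e^{-it|p|^2}e_p+z_p$ solves $i\partial_t\psi_p=(H_0+V)\psi_p$. Expanding $UfU^*$ shows that
\[
\rho=\int f(|p|^2)(|\psi_p|^2-1)\db p+\rho[U\gamma_0U^*].
\]
With $y_p=(H_0-|p|^2)z_p=(H_0-|p|^2)\psi_p$, we compute
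\[
\partial_t|\psi_p|^2=2\Im(\overline{\psi_p}\,y_p),\qquad\frac d{dt}(z_p,y_p)=2\Im(y_p,V\psi_p)=-\int V\partial_t|\psi_p|^2 .
\]
By \eqref{est:h}, $\|\partial_t|\psi_p|^2\|_{H^{2-\sigma}}\le C(t)\jb p^4$, which is integrable against $f(|p|^2)$. By Lemma~\ref{lem:data}, $\gamma_0=\sum c_j(u_j,\cdot)u_j$ with $\sum|c_j|\|u_j\|_{H^2}^2<\infty$, and the same computation applies to each $Uu_j$. Hence $\rho\in C^1_tH^{2-\sigma}$, and
\[
\int_0^\infty J(E)\,dE+\Tr(H_0U\gamma_0U^*)+\frac12\int V\rho
\]
is conserved. As $\widehat w\ge0$, we obtain
\begin{equation}\label{est:energy}
\int_0^\infty\Big(J(E)+\Tr(P_E^\perp U\gamma_0U^*)\Big)\,dE\le C .
\end{equation}

\emph{Step 2: use of $\Gamma_0\ge0$.} Let $f_E=\min(f,f(E))$, and split $B_E=P_E(\Gamma_0-f(E))P_E$ into positive and negative parts, $B_E=B_E^+-B_E^-$. We have both $B_E\ge-f(E)$ and $B_E\ge P_E\gamma_0P_E$. The min-max principle and Lemma~\ref{lem:data} give
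\[
\|B_E^-\|_{\tr}\le\sum_j\min(f(E),s_j)\lesssim f(E)^{1/3}.
\]
Also $\|P_E^\perp\gamma_0\|_{\tr}\lesssim\jb E^{-2}$. Therefore
\begin{equation}\label{eq:split}
\Gamma_0=f_E+B_E^++K_E,\qquad K_E=\gamma_0-P_E\gamma_0P_E-B_E^-,\qquad\|K_E\|_{\tr}\le C_1\jb E^{-4/3}.
\end{equation}
Let $\omega(E)$ be the integrand in \eqref{est:energy} plus $C_1\jb E^{-4/3}$. We have $B_E^++K_E=(f-f(E))P_E+\gamma_0$, and \eqref{def:J} gives $\Tr(P_E^\perp U(f-f(E))P_EU^*P_E^\perp)\le J(E)$. Consequently,
\begin{equation}\label{est:omega}
0\le\Tr(P_E^\perp UB_E^+U^*P_E^\perp)\le\omega(E),\qquad J\le\omega+C,\qquad\int_0^\infty\omega\,dE\lesssim1 .
\end{equation}

\emph{Step 3: Hilbert--Schmidt bounds.} Let $Y_E=Uf_EU^*-f_E=[X,f_E]U^*$. We have
\[
|f_E(e)-f_E(e')|^2\le2\int_E^\infty|f'(r)|\,|f(e')-f(r)|\,|\one_{e>r}-\one_{e'>r}|\,dr .
\]
Integrating against $\nu$ and using (H2) and \eqref{est:omega},
\begin{equation}\label{est:Y}
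\|Y_E\|_{\HS}^2\le2\int_E^\infty|f'(r)|J(r)\,dr\lesssim\jb E^{-d-1}.
\end{equation}
In particular, $\gamma=Y_0+U\gamma_0U^*$ is bounded in $\HS$. By \eqref{eq:split},
\begin{equation}\label{eq:high}
P_E^\perp\gamma=P_E^\perp\big(Y_E+UB_E^+U^*+UK_EU^*\big).
\end{equation}
As $\|B_E^+\|\lesssim1$, this gives $\|P_E^\perp\gamma\|_{\HS}^2\lesssim\omega(E)+\jb E^{-2}$. Integration in $E$ bounds $\|\jb\nabla\gamma\|_{\HS}$.

\emph{Step 4: the bound in $\cX$.} For $j\ge0$, choose $E_j\in[4^j,2\cdot4^j]$ with $\sum4^j\omega(E_j)\lesssim1$. Put $\Pi_j=P_{E_j}^\perp$, $Q_j=\Pi_j-\Pi_{j+1}$ and $\gamma^j=\Pi_j\gamma\Pi_j$. Then $\gamma^j-\gamma^{j+1}=Q_j\gamma^j+\Pi_{j+1}\gamma^jQ_j$. By \eqref{eq:split}--\eqref{eq:high},
\[
\|\gamma^j-\gamma^{j+1}\|_\cX\lesssim2^{j\sigma}2^{-j(d+1)}+4^j\big(\omega(E_j)+4^{-4j/3}\big),
\]
which is summable. Also $\|\gamma-\Pi_0\gamma\Pi_0\|_\cX\lesssim\|\gamma\|_{\HS}$, and $\gamma^j\to0$ strongly. So $\|\gamma\|_\cX\lesssim1$, the solution is global, and $v\lesssim1$.

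Finally, \eqref{Duhamel} and the bound on $\|\jb\nabla\gamma\|_{\HS}$ give $\|\gamma(t)-\gamma(s)\|_{\HS}\lesssim|t-s|^{1/2}$. Lemma~\ref{lem:X}(b) yields the H\"older estimate for $V$.
\end{proof}

\subsection{Integrability of the potential}
Fix $\delta=1/(5d)$.

\begin{proposition}\label{prop:L1}
There is $\epsilon_*=\epsilon_*(M)>0$ with the following property. If $\|V(t)\|_{L^\infty}\le\epsilon_*$ for $T_0\le t<T_1\le\infty$, then
\[
\int_0^{T_1}\jb t^{\delta/2}v(t)\,dt\le C(M,T_0).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: local smallness of $\gamma$.} Let $\lambda(t)=\sup\{\|h\gamma(t)\|_{\HS}:\|h\|_{H^\sigma}\le1\}\lesssim1$. If $\chi_y$ is the kernel of $e^{-\tau H_0}$ centered at $y$, then Proposition~\ref{prop:bound} gives
\[
\lambda(t)\lesssim\|(1-e^{-\tau H_0})\gamma(t)\|_{\HS}+\sup_y\|\gamma(t)\chi_y\|_{L^2}\lesssim\tau^{1/2}+\sup_y\|\gamma(t)\chi_y\|_{L^2}.
\]
With $\Omega=U(t,0)e^{itH_0}$, we have
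\[
\gamma(t)=\Gamma(t)(1-\Omega)+(\Omega-1)f+U(t,0)\gamma_0e^{itH_0}.
\]
Let $L\ge1$ and $T_0+L\le t<T_1$. Splitting the integral at $s=t-L$ and using the dispersive estimate,
\[
\|(\Omega-1)u\|_{L^2}\le\int_0^t\|V(s)e^{i(t-s)H_0}u\|_{L^2}\,ds\lesssim L\epsilon_*\|u\|_{L^2}+L^{-1/2}\|u\|_{L^1}.
\]
Also $\|\gamma_0e^{itH_0}u\|_{L^2}\lesssim t^{-d/2}\|u\|_{L^1}$, and $f$ is bounded on $L^1$. Thus $\lambda(t)\lesssim\tau^{1/2}+C_\tau(L\epsilon_*+L^{-1/2})$. Choosing $\tau$, $L$ and $\epsilon_*$ in this order, we can make $\lambda$ as small as we wish on $[T_0+L,T_1)$.

\emph{Step 2: the source term.} Put $\|S\|_\cY=\|S\|_{H^{2-\sigma}}+\||k|^{-\delta}\widehat S\|_{L^2(|k|\le1)}$. Lemma~\ref{lem:X} gives
\[
\|S_s(\tau)\|_{H^{2-\sigma}}\lesssim\lambda(s)^\theta v(s).
\]
Since $\gamma V=(V\gamma)^*$, Lemma~\ref{lem:disp} applies to both terms of the commutator. We use it with $r=\infty$, and with $r=4d$ together with the Hausdorff--Young and H\"older inequalities. This gives
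\[
\|S_s(\tau)\|_{L^2}\lesssim\tau^{-\frac d2}v(s),\qquad\||k|^{-1/5}\widehat S_s(\tau)\|_{L^2(|k|\le1)}\lesssim\tau^{-\frac d2+\frac14}v(s).
\]
Interpolating the first and the last of these three bounds, with weights $1-\frac1d$ and $\frac1d$, we find
\[
\|S_s(\tau)\|_\cY\lesssim v(s)\min\big\{\lambda(s)^{\theta/2}(1+\tau^{-1/2}),\ \tau^{-5/4}\big\}.
\]
Hence $\int_0^\infty\jb\tau^{\delta/2}\|S_s(\tau)\|_\cY\,d\tau\le\Theta(\lambda(s))\,v(s)$, where $\Theta$ is locally bounded and $\Theta(\lambda)\to0$ as $\lambda\to0$. Lemma~\ref{lem:data} gives $\|\rho^0(t)\|_\cY\lesssim\jb t^{\delta-d/2}$.

\emph{Step 3: absorption.} By Proposition~\ref{prop:Green}, $\min(1,|k|)^\delta|G_k(t)|\lesssim\jb t^{-1-\delta}$. Therefore
\[
v(t)\lesssim\|S(t)\|_\cY+\int_0^t\jb{t-s}^{-1-\delta}\|S(s)\|_\cY\,ds .
\]
Using \eqref{eq:S} and Fubini's theorem, we get for every $T<T_1$
\[
\int_0^T\jb t^{\delta/2}v\,dt\le C+C\int_0^T\Theta(\lambda(s))\jb s^{\delta/2}v\,ds .
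\]
By Step 1 we can arrange that $C\Theta(\lambda(s))\le\frac12$ for $s\ge T_0+L$. That part of the integral is absorbed, and the rest is bounded because $v\lesssim1$.
\end{proof}

\subsection{Weighted estimates on the profile}
\begin{proposition}\label{prop:weighted}
If $\int_0^\infty v\,dt\le C_0$, then \eqref{est:main} and \eqref{est:scat} hold with a constant depending on $M$ and $C_0$.
\end{proposition}
\begin{proof}
Introduce the norm $[g]_t=\sup_y\int|g(k,y+kt)|\,dk$, and let $b(t)=[g(t)]_t$. This norm is invariant under translations of $(k,\eta)$. Moreover,
\[
[g]_t\lesssim\jb t^{-d}\|g\|_N,\qquad\|\widehat V(t)\|_{L^1}\lesssim\min(v(t),b(t)).
\]
Since $\jb{k,\eta}^N\lesssim\jb{\ell,\ell s}^N+\jb{k-\ell,\eta-\ell s}^N$, we have
\begin{equation}\label{est:RNL}
\|\mathcal R^{NL}(t)\|_N\lesssim\int_0^tb(s)\|g(s)\|_N\,ds .
\end{equation}
Here, when the weight falls on $\widehat V$, we used $\int|g(s,k-\ell,\eta-\ell s)|\,d\ell\le b(s)$. Since $\jb{k,\eta}\lesssim\jb{k,ks}\jb{\eta-ks}$, we also have
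\begin{equation}\label{est:RL}
\jb{k,\eta}^N|\mathcal R^L(t,k,\eta)|\lesssim\int_0^t\frac{\min(1,|k|)}{\jb{\eta-ks}^2}\jb{k,ks}^N|\widehat\rho(s,k)|\,ds .
\end{equation}
These bounds and their versions for differences allow us to include $\|g\|_N$ in the norm used for the Picard iteration. So $\|g(t)\|_N$ is locally bounded up to a possible blow-up time, and an a priori bound suffices.

We first show that $b$ is integrable. For $s\le t$,
\[
\int|\widehat V(s,k)||\Phi(y+k(t-s))|\,dk\lesssim\min\big(\|\widehat V(s)\|_{L^1},(t-s)^{-d/2}\|\widehat V(s)\|_{L^2}\big)\lesssim\jb{t-s}^{-d/2}v(s).
\]
Fix $t$. By \eqref{eq:g} and translation invariance, for $t'\le t$,
\[
[g(t')]_t\lesssim\jb t^{-d}+\int_0^t\jb{t-s}^{-d/2}v(s)\,ds+\int_0^{t'}v(s)[g(s)]_t\,ds .
\]
Gronwall's lemma in $t'$ bounds $b(t)$ by a multiple of the first two terms. As $d\ge3$, we get $\int b\,dt\lesssim1$.

Now let $I(t)=\varepsilon+\int_0^tb(s)\|g(s)\|_N\,ds$. By Lemma~\ref{lem:data} and \eqref{est:RNL}, $\jb{k,kt}^N|\widehat S(t,k)|\lesssim I(t)$. Proposition~\ref{prop:Green} and $\jb{k,kt}\lesssim\jb{k,ks}\jb{k(t-s)}$ give the same bound for $\widehat\rho$. Then \eqref{est:RL} gives $\|\mathcal R^L(t)\|_N\lesssim I(t)$. Thus $\|g(t)\|_N\lesssim I(t)$, and Gronwall's lemma yields $\|g(t)\|_N\lesssim\varepsilon$ for all $t$. This contains the first estimate in \eqref{est:main}. The second follows by integrating in $k$.

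Finally, since $p\mapsto f(|p|^2)$ lies in $H^1$,
\[
\|\partial_t\mu\|_{\HS}\le\|[V,f]\|_{\HS}+2\|V\|_{L^\infty}\|\gamma\|_{\HS}\lesssim\|\nabla V\|_{L^2}+\|V\|_{L^\infty}\lesssim\varepsilon\jb t^{-1-d/2}.
\]
Integration in time gives \eqref{est:scat}.
\end{proof}

\section{Large time limits}\label{sec:limits}
\subsection{Wave operators}
Let $W\in L^\infty(\RR;L^2\cap L^\infty)$ be real, and let $U_W$ be the propagator of $H_0+W(t)$. For $u\in L^1\cap L^2$, we have $\|W(t)e^{-itH_0}u\|_{L^2}\le C\jb t^{-d/2}$. By Cook's argument \cite{Cook}, the limits
\begin{equation}\label{def:Omega}
\Omega_\pm[W]u=\lim_{t\to\pm\infty}U_W(0,t)e^{-itH_0}u=u+i\int_0^{\pm\infty}U_W(0,t)W(t)e^{-itH_0}u\,dt
\end{equation}
exist and define isometries. Put $\mathbf S[W]=\Omega_+[W]^*\Omega_-[W]$. From the definition,
\begin{equation}\label{eq:shift}
\Omega_\pm[W(\cdot+s)]=U_W(s,0)\Omega_\pm[W]e^{isH_0},\qquad\mathbf S[W(\cdot+s)]=e^{-isH_0}\mathbf S[W]e^{isH_0}.
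\end{equation}
Suppose that $W_n$ is bounded in $L^\infty(\RR;L^2\cap L^\infty)$ and $W_n\to W$ pointwise. Then Duhamel's formula and dominated convergence show that $U_{W_n}(t,s)\to U_W(t,s)$ and $\Omega_\pm[W_n]\to\Omega_\pm[W]$ strongly.

The next lemma follows the method of \cite{EW,We}. An average over the velocity replaces the usual pointwise decay of the potential.

\begin{lemma}\label{lem:inverse}
Among continuous $W$ as above, $\mathbf S[W]$ determines $W(0,\cdot)$.
\end{lemma}
\begin{proof}
Write $u(t)=e^{-itH_0}u$ and $c(u)=\int_\RR\|W(t)u(t)\|_{L^2}\,dt$. By \eqref{def:Omega},
\[
i(u,(\mathbf S-1)u)=\int_\RR\big(W(t)u(t),U_W(t,0)\Omega_-u\big)\,dt,\qquad\|U_W(t,0)\Omega_-u-u(t)\|_{L^2}\le c(u).
\]
Hence $i(u,(\mathbf S-1)u)$ differs from $\iint W|u(t)|^2\,dx\,dt$ by at most $c(u)^2$.

Take $u=e_{\Lambda\xi}\,\phi$, where $\phi>0$, $\phi^2$ is the standard Gaussian density centered at $y$, $\xi$ is a standard Gaussian random vector, and $\Lambda\to\infty$. By Galilean invariance, $\mathbb E|u(t)|^2$ is the convolution of $|e^{-itH_0}\phi|^2$ with the law of $2\Lambda t\xi$. It is a probability density bounded by $C\jb{\Lambda t}^{-d}$. Minkowski's inequality gives
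\[
(\mathbb E\,c(u)^2)^{1/2}\le C\int_\RR\jb{\Lambda t}^{-d/2}dt\le C\Lambda^{-1}.
\]
Substitute $\tau=\Lambda t$. By dominated convergence, with majorant $C\jb\tau^{-d/2}$,
\[
\lim_{\Lambda\to\infty}i\Lambda\,\mathbb E(u,(\mathbf S-1)u)=\int_\RR\!\int\widehat W(0,k)e^{ik\cdot y-(\frac12+2\tau^2)|k|^2}\db k\,d\tau
=\sqrt{\frac\pi2}\int\frac{\widehat W(0,k)e^{-|k|^2/2}}{|k|}e^{ik\cdot y}\db k .
\]
The last integrand is in $L^1$ and $y$ is arbitrary, so $\widehat W(0,\cdot)$ is determined.
\end{proof}

\subsection{Limits are stationary}
\begin{proposition}\label{prop:rigid}
Let $\gamma_0\in\cD_M$, $t_n\to\infty$ and $x_n\in\RR^d$. A subsequence of $V_n(t,x)=V(t+t_n,x+x_n)$ converges locally uniformly to a stationary potential.
\end{proposition}
\begin{proof}
Extend $V$ by zero to $t<0$. Let $\tau_nu=u(\cdot-x_n)$ and $\Gamma_n(t)=\tau_n^*\Gamma(t+t_n)\tau_n$. By Proposition~\ref{prop:bound} and Arzel\`a--Ascoli, a subsequence of $V_n$ converges locally uniformly to a continuous $W\in L^\infty(\RR;H^\sigma)$. We may also assume that $\Gamma_n(0)$ converges weakly to some $\Gamma_*\ge0$.

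We claim that
\begin{equation}\label{eq:intertwine}
\Gamma_*\Omega_\pm[W]=\Omega_\pm[W]f .
\end{equation}
Let $K_\pm=\Gamma_0\Omega_\pm[V]-\Omega_\pm[V]f$. Since $\Omega_-[V]=1$, we have $K_-=\gamma_0$. The operator $K_+$ is the strong limit of $U(0,t)\gamma(t)e^{-itH_0}$, which is bounded in $\HS$. So both $K_\pm$ are Hilbert--Schmidt. By \eqref{eq:shift},
\[
\|(\Gamma_n(0)\Omega_\pm[V_n]-\Omega_\pm[V_n]f)u\|_{L^2}=\|K_\pm e^{it_nH_0}\tau_nu\|_{L^2}.
\]
This tends to zero, because $e^{it_nH_0}\tau_nu\rightharpoonup0$ by dispersion. As $\Omega_\pm[V_n]\to\Omega_\pm[W]$ strongly, \eqref{eq:intertwine} follows.

Consequently $f\,\mathbf S[W]=\Omega_+[W]^*\Gamma_*\Omega_-[W]=\mathbf S[W]f$. By (H1), $H_0$ is a Borel function of $f(H_0)$, so $\mathbf S[W]$ commutes with $e^{isH_0}$. Now \eqref{eq:shift} and Lemma~\ref{lem:inverse} give $W(s,\cdot)=W(0,\cdot)$ for every $s$.

Let $H=H_0+W$. For each $t$, $\Gamma_n(t)$ converges weakly to $\Gamma_*(t)=e^{-itH}\Gamma_*e^{itH}$. By Lemma~\ref{lem:X}(c), the operators $\Gamma_*(t)-f$ lie in the set
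\[
\{A:\ \|A\|_\cX\le C,\ f+A\ge0,\ w\star\rho_A=W\},
\]
and this set is convex and weakly compact. Let $\bar\gamma$ be a weak limit point of $T^{-1}\int_0^T(\Gamma_*(t)-f)\,dt$ as $T\to\infty$. It lies in the same set, and $f+\bar\gamma$ commutes with $e^{itH}$.
\end{proof}

\subsection{Absence of stationary potentials}
\begin{proposition}\label{prop:none}
Under \textup{(S1)} or \textup{(S2)}, zero is the only stationary potential.
\end{proposition}
\begin{proof}
Let $W=w\star\rho_{\bar\gamma}$ be stationary, $H=H_0+W$ and $\bar\Gamma=f+\bar\gamma$. Put $I=\int W\rho_{\bar\gamma}=\int\widehat w|\widehat\rho_{\bar\gamma}|^2\db k$. Then
\begin{equation}\label{est:Ilower}
\|W\|_{L^2}^2\le\|\widehat w\|_{L^\infty}I,\qquad\|\nabla W\|_{L^2}^2\le\||k|^2\widehat w\|_{L^\infty}I .
\end{equation}

\emph{Step 1: an upper bound on $I$.} Koch and Tataru \cite{KT} proved that $-\Delta+W$ has no positive eigenvalue if $W\in L^{(d+1)/2}$. This applies here, as $W\in L^2\cap L^\infty$. Extend $f$ to a function in $C_0(\RR)$. Since $W$ vanishes at infinity, $f(H)-f(H_0)$ is compact. So $\bar\Gamma-f(H)$ is compact and commutes with $H$. Its eigenspaces for nonzero eigenvalues are finite dimensional, hence spanned by eigenvectors of $H$. Therefore
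\[
\bar\Gamma=F(H)+\Gamma_b,\qquad F(e)=f(e)\one_{e>0},\qquad\Gamma_b=\bar\Gamma\,\one(H\le0)\ge0 .
\]
As $\bar\gamma\in\HS$, we can write $\bar\gamma u=\int u_p\widehat u(p)\db p$ with $u_p\in L^2$ for almost every $p$. The commutation relation reads $H\bar\gamma-\bar\gamma H_0=\bar\Gamma W-Wf$. Multiplying by $(H+i)^{-1}$ and comparing kernels, we get
\[
(H-|p|^2)u_p=(\bar\Gamma-f(|p|^2))We_p
\]
for almost every $p$. Since $|p|^2$ is not an eigenvalue,
\[
u_p=-h_p(H)We_p+(H-|p|^2)^{-1}\Gamma_bWe_p,\qquad h_p(e)=\frac{f(|p|^2)-F(e)}{e-|p|^2}.
\]
The operator $(H-|p|^2)^{-1}\Gamma_b$ is nonpositive. Moreover, $h_p\ge0$ on $(0,\infty)$, and $h_p\ge-f(|p|^2)/|p|^2$ everywhere. By the definition of the density,
\begin{equation}\label{est:Iupper}
I=\lim_{E\to\infty}\int_{|p|^2\le E}(We_p,u_p)\db p\le-\int(We_p,h_p(H)We_p)\db p\le\kappa_f\|W\|_{L^2}^2 .
\end{equation}
Together with \eqref{est:Ilower}, this gives $W=0$ under (S1).

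\emph{Step 2: the case \textup{(S2)}.} Suppose that no $\eta_0$ works. Then there are $w_n\ge0$ with $\widehat w_n(0)\le A$ and $\||k|^2\widehat w_n\|_{L^\infty}\to0$, and corresponding stationary potentials $W_n\ne0$. By Lemma~\ref{lem:X}(b), $W_n\ge-a$ with $a=A\rho_f$. By \eqref{est:Ilower} and \eqref{est:Iupper}, $\|\nabla W_n\|_{L^2}=o(\|W_n\|_{L^2})$.

Write $H_n=H_0+W_n$. For fixed $p$ and $h\in C_0([-a,\infty))$, we claim that
\begin{equation}\label{est:semi}
\|h(H_n)W_ne_p-h(|p|^2+W_n)W_ne_p\|_{L^2}=o(\|W_n\|_{L^2}).
\end{equation}
It suffices to treat $h(e)=(e-z)^{-1}$ with $z<-a$, since these functions have dense span. The function $u=W_n/(|p|^2+W_n-z)$ satisfies $|\nabla u|\le C|\nabla W_n|$ and
\[
(H_n-z)(ue_p)=W_ne_p-(\Delta u+2ip\cdot\nabla u)e_p .
\]
Since $H_n\ge H_0-a$, the resolvent $(H_n-z)^{-1}$ is uniformly bounded from $H^{-1}$ to $L^2$. This proves \eqref{est:semi}.

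Along a subsequence, the law of $W_n(x)$ under the probability measure $W_n^2\,dx/\|W_n\|_{L^2}^2$ converges vaguely to a finite measure $\pi_*$ on $[-a,\infty)$. For $p\ne0$, the function $h_p$ is bounded, vanishes at infinity, and is continuous except at $0$. Also $\pi_*(\{-|p|^2\})=0$ for almost every $p$. For such $p$, \eqref{est:semi} implies
\[
\|W_n\|_{L^2}^{-2}(W_ne_p,h_p(H_n)W_ne_p)\longrightarrow\int h_p(|p|^2+s)\,d\pi_*(s).
\]
We apply Fatou's lemma, with the integrable lower bound $-f(|p|^2)/|p|^2$. By \eqref{est:Ilower} and \eqref{est:Iupper},
\[
\iint h_p(|p|^2+s)\db p\,d\pi_*(s)\le-1/A .
\]
But the inner integral is nonnegative. This is clear for $s\ge0$. For $s<0$, it is a positive multiple of
\[
\frac1{|s|}\int_0^\infty f(e)\big((e+|s|)^{\frac d2-1}-e^{\frac d2-1}\big)\,de .
\]
This contradiction completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:limits}}
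Global existence and the description of the limits are Propositions~\ref{prop:bound} and~\ref{prop:rigid}. Clearly \eqref{est:main} forces all limits to vanish.

Conversely, suppose that all limits vanish for some $\gamma_0\in\cD_M$. Choosing $x_n$ where $|V(t_n,\cdot)|$ is maximal shows that $\|V(t)\|_{L^\infty}\to0$. Fix $T_0\ge1$ with $\|V(t)\|_{L^\infty}\le\epsilon_*/2$ for $t\ge T_0$.

Let $V'$ be the potential of another datum $\gamma_0'\in\cD_M$, and let $T_1\in[T_0,\infty]$ be the first time from $T_0$ on at which $\|V'\|_{L^\infty}\ge\epsilon_*$. If $T_1$ is finite, the H\"older continuity of $V'$ and Proposition~\ref{prop:L1} give
\[
\jb{T_1}^{\delta/2}\lesssim\int_{T_1-1}^{T_1}\jb t^{\delta/2}\|V'(t)\|_{H^\sigma}\,dt\le C(M,T_0).
\]
So either $T_1=\infty$, or $T_1\le T_2$ for some $T_2=T_2(M,T_0)$. Continuous dependence on $[0,T_2]$ excludes the second case when $\gamma_0'$ is close to $\gamma_0$ in $\cX$. Propositions~\ref{prop:L1} and~\ref{prop:weighted} then give \eqref{est:main}--\eqref{est:scat}, with one constant on a neighborhood of $\gamma_0$ in $\cD_M$. This proves Theorem~\ref{thm:limits}.

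If zero is the only stationary potential, every $\gamma_0\in\cD_M$ has such a neighborhood. Finitely many of them cover $\cD_M$, by Lemma~\ref{lem:data}. Together with Proposition~\ref{prop:none}, this proves Theorem~\ref{thm:main}.\qed

\appendix
\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}
We look for a potential $W$ such that the density of $f(H)\one(H>0)-f(H_0)$, with $H=H_0+W$, has a Fourier transform of the same sign as $\widehat W$. The interaction is then defined as the ratio. We first do this in the low temperature limit, where the gas is described by a single solution of $H\psi=0$. In Steps 1--3, all functions are real and radial.

\medskip\noindent\emph{Step 1: a sign-changing solution.}
Let $j(|x|)$ be the mean of $e^{ix\cdot\xi}$ over $|\xi|=1$, and let $r_1$ be its first positive zero. For small $\epsilon$, average $j(\kappa|x|)$ against a smooth probability density in $\kappa$ that is supported in $|\kappa-1|\le\epsilon$ and bounded by $C/\epsilon$. The result tends to $j$ uniformly as $\epsilon\to0$. Multiplying it by a bounded positive constant, we obtain a Schwartz function $\rho_*$ with
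\[
\min\rho_*=-1,\qquad\operatorname{supp}\widehat\rho_*\subset\Sigma_\epsilon=\{||k|-1|\le\epsilon\},\qquad\|\rho_*\|_{L^2}\le C\epsilon^{-1/2},
\]
whose minimum is attained at a radius larger than $r_1$. Since $|j(r_1|k|)|\le C\epsilon$ on $\Sigma_\epsilon$, Cauchy--Schwarz allows us to fix $\epsilon$ so small that
\begin{equation}\label{est:shell}
\operatorname{supp}\widehat\varrho\subset\Sigma_\epsilon,\quad\|\varrho\|_{L^2}\le2\|\rho_*\|_{L^2}\quad\Longrightarrow\quad|\varrho(r_1)|\le C\epsilon^{3/2}\epsilon^{-1/2}<1 .
\end{equation}
The function $\psi_*=(1+\rho_*)^{1/2}$ is Lipschitz, and $\psi_*-1\in H^1$. Fix $\Lambda>0$ with $\|\nabla\psi_*\|_{L^2}\le\Lambda\|\rho_*\|_{L^2}$. Choose $0\le b_n\in C_c^\infty(\RR^d\setminus\{0\})$ equal to $\Lambda$ on $\Sigma_\epsilon$ and increasing to $\infty$ at every other nonzero point. On $1+\dot H^1$ define
\[
\mathcal F_n(\psi)=\|\nabla\psi\|_{L^2}^2+\tfrac12\|b_n(-i\nabla)(\psi^2-1)\|_{L^2}^2 .
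\]
Since $\nabla(\psi^2)\in L^2+L^{d/(d-1)}$, this functional is finite and $C^1$. It is also weakly lower semicontinuous, and $\mathcal F_n(\psi_*)\le2\Lambda^2\|\rho_*\|_{L^2}^2$. Recall that $|\psi(r)-1|\lesssim r^{1-d/2}\|\nabla\psi\|_{L^2}$, and that weak convergence implies locally uniform convergence on $r>0$.

For large $n$, every $\psi$ with $\mathcal F_n(\psi)\le\mathcal F_n(\psi_*)$ satisfies $\psi(r_1)\ne0$. Otherwise, a sequence of counterexamples has a weak limit $\psi$ with $\psi(r_1)=0$. For test functions $\phi$ with $\widehat\phi\in C_c^\infty(\RR^d\setminus\{0\})$, the function $\varrho=\psi^2-1$ satisfies
\[
|(\phi,\varrho)|\le2\Lambda\|\rho_*\|_{L^2}\lim_n\|b_n(-i\nabla)^{-1}\phi\|_{L^2}=2\|\rho_*\|_{L^2}\|\one_{\Sigma_\epsilon}(-i\nabla)\phi\|_{L^2}.
\]
As $\varrho$ vanishes at infinity, it has no polynomial part. So it satisfies the hypotheses of \eqref{est:shell}, which contradicts $\varrho(r_1)=-1$.

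Fix such an $n$ and put $b=b_n$. Minimize $\mathcal F_n$ over the functions that have a zero in $r\ge r_1$. This class contains $\psi_*$, and the zeros stay bounded along a minimizing sequence. So a minimizer $\psi$ exists, and $\psi(r_1)\ne0$. Changing the sign of $\psi$ inside a zero does not change $\mathcal F_n$, so we may assume that $\psi(r_1)<0$. This condition is open and implies membership in the class. Hence $\psi$ is an unconstrained critical point:
\[
-\Delta\psi+W_0\psi=0,\qquad\widehat W_0=b^2\,\widehat\varrho_0,\qquad\varrho_0=\psi^2-1 .
\]
Here $W_0\in L^2$ is smooth, and $W_0\ne0$ because $\psi\not\equiv1$.

\medskip\noindent\emph{Step 2: dependence on the potential.}
Let $\Sigma\not\ni0$ be a compact annulus whose interior contains $\operatorname{supp}b$, and consider $W\in L^2$ with $\operatorname{supp}\widehat W\subset\Sigma$. Then
\begin{equation}\label{est:radial}
\int|\widehat W(\ell)|\,|k-\ell|^{-2}\,d\ell\lesssim\jb k^{-2}\|W\|_{L^2}.
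\end{equation}
This is clear for large $k$. For bounded $k$, use $|k-\ell|^{-2}\le||k|-|\ell||^{-1/4}|k-\ell|^{-7/4}$. The last factor has bounded spherical means, and we apply Cauchy--Schwarz in $|\ell|$.

Let $\mathcal A$ be the space of radial $h$ with $\jb k^d\widehat h\in C_0(\RR^d)$. By \eqref{est:radial}, $WH_0^{-1}$ acts on $\mathcal A$ with norm $O(\|W\|_{L^2})$. It is compact: this follows from Arzel\`a--Ascoli if $\widehat W$ is smooth, and by approximation in general. If $(1+W_0H_0^{-1})h=0$, then $H_0^{-1}h$ is a smooth radial solution of $(H_0+W_0)u=0$ that vanishes at infinity. By ODE uniqueness it is a multiple of $\psi$, hence zero. So $1+WH_0^{-1}$ is invertible on $\mathcal A$ for $W$ near $W_0$.

For such $W$, set
\[
h=-(1+WH_0^{-1})^{-1}(WH_0^{-1}W),\qquad u=-H_0^{-1}(W+h),\qquad\psi_W=1+u .
\]
Then $h=Wu$, so $(H_0+W)\psi_W=0$, and $\psi_W\to1$ at infinity. In particular $\psi_{W_0}=\psi$. On $\Sigma$, the function $\varrho_W=\psi_W^2-1$ satisfies
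\begin{equation}\label{eq:rhoW}
\widehat\varrho_W=-2|k|^{-2}\widehat W+\mathcal N(W),\qquad\mathcal N(W)=-2|k|^{-2}\widehat h+(2\pi)^{-d}\,\widehat u*\widehat u .
\end{equation}
The map $\mathcal N$ is Lipschitz near $W_0$, from $L^2$ to $C(\Sigma)$. Indeed, $W\mapsto h$ is Lipschitz into $\mathcal A$. In $\widehat u*\widehat u$, the term with two factors $\widehat W$ is bounded by Cauchy--Schwarz, and the mixed terms by \eqref{est:radial}. In the term with two factors $\widehat h$, the integrable singularities $|\ell|^{-2}$ and $|k-\ell|^{-2}$ are separated for $k\in\Sigma$.

\medskip\noindent\emph{Step 3: a strict sign condition.}
By \eqref{eq:rhoW}, $\widehat\varrho_0=\mathcal N(W_0)/(1+2b^2|k|^{-2})$ is continuous on $\Sigma$. For small $\eta>0$, let $\mathcal O=\{b\ne0,\ |\widehat\varrho_0|>\eta\}$. The measure of $\{k\in\Sigma:0<|\widehat\varrho_0|\le\eta\}$ tends to zero with $\eta$, so $\|\widehat W_0\|_{L^2(\mathcal O^c)}=o(\eta)$. We can thus choose $W\ne0$ with
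\[
\widehat W\in C_c^\infty(\mathcal O),\qquad0\le\widehat W/\widehat W_0\le1\ \text{ on }\mathcal O,\qquad\|W-W_0\|_{L^2}=o(\eta).
\]
The operator $H_0^{-1}W$ is compact on the full space $C_0(\RR^d)$. After multiplying $W$ by a constant slightly less than $1$, we may therefore assume that $1+H_0^{-1}W$ is invertible there. On $\mathcal O$, \eqref{eq:rhoW} gives
\[
\widehat\varrho_W=\widehat\varrho_0+2|k|^{-2}(\widehat W_0-\widehat W)+o(\eta),
\]
and the middle term is zero or has the sign of $\widehat\varrho_0$. Fixing $\eta$ small, we obtain a Schwartz potential $W$ with
\begin{equation}\label{eq:sign}
\widehat\varrho_W\ne0\quad\text{and}\quad\widehat W\,\widehat\varrho_W\ge0\qquad\text{on }\operatorname{supp}\widehat W .
\end{equation}

\medskip\noindent\emph{Step 4: functions of $H=H_0+W$.}
For a real Schwartz function $\phi$ on $\RR$, the operator $Z=\phi(H)-\phi(H_0)$ has a Schwartz kernel that depends continuously on $\phi$. Indeed, $\jb\nabla^nZ$ is bounded for every $n$, by elliptic regularity. The resolvent identity gives
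\[
\big\|\jb x^n\big((H-z)^{-1}-(H_0-z)^{-1}\big)\big\|=\|\jb x^n(H_0-z)^{-1}W(H-z)^{-1}\|\le C_n(\jb z/|\Im z|)^{n+2},
\]
so $\jb x^nZ$ is bounded by the Helffer--Sj\"ostrand formula. Hence $(H_0+|x|^2)^nZ$ is Hilbert--Schmidt for all $n$. Since $Z=Z^*$, the claim follows.

The operator $H$ has finitely many negative eigenvalues, and zero is not an eigenvalue by Step 3. For $\beta>0$, extend $f(\beta\,\cdot)$ to a Schwartz function on $\RR$ that vanishes at these eigenvalues. This shows that
\[
\gamma_\beta=f(\beta H)\one(H>0)-f(\beta H_0)
\]
has a Schwartz kernel. Its density is radial.

\medskip\noindent\emph{Step 5: positive temperature.}
We claim that, as $\beta\to\infty$,
\begin{equation}\label{eq:lowT}
\beta^{d/2}\,\widehat\rho_{\gamma_\beta}\longrightarrow\rho_f\,\widehat\varrho_W\qquad\text{uniformly on }\Sigma .
\end{equation}
We use the eigenfunction expansion for short-range potentials \cite{Ag}. It states that, for $\phi$ bounded and compactly supported, $\phi(H)\one(H>0)$ has kernel $\int\phi(|p|^2)\psi_p(x)\overline{\psi_p(y)}\db p$, where
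\[
\psi_p=e_p-(H_0-|p|^2-i0)^{-1}W\psi_p .
\]
For $|p|\le1$, the kernel of this free resolvent is continuous in $p$ and bounded by $C(|x|^{2-d}+|x|^{(1-d)/2})$. Since $1+H_0^{-1}W$ is invertible on $C_0$, it follows that $\psi_p-e_p\to\psi_W-1$ uniformly as $p\to0$.

Let $\chi\in C_c^\infty$ equal $1$ near $0$ and be supported in $|k|<\frac12\operatorname{dist}(0,\Sigma)$. Put $\psi_p^\flat=\chi(-i\nabla)\psi_p$. The Fourier transform of $|\psi_p^\flat|^2-1$ vanishes near $\Sigma$. For small $p$,
\[
\psi_p-\psi_p^\flat=-(1-\chi(-i\nabla))(H_0-|p|^2)^{-1}W\psi_p,
\]
which converges in $L^1\cap L^2$ as $p\to0$. The functions $\psi_p^\flat$ are uniformly bounded and converge pointwise. So $|\psi_p|^2-|\psi_p^\flat|^2$ converges in $L^1$, and the Fourier transform of $|\psi_p|^2-1$ tends to $\widehat\varrho_W$ uniformly on $\Sigma$.

Now split $f(\beta e)$ with a fixed smooth cutoff to small $e$. The part away from zero is $O(\beta^{-n})$ in every Schwartz seminorm, for every $n$, and is negligible by Step 4. For the other part, we use that $\beta^{d/2}f(\beta|p|^2)\db p$ concentrates at $p=0$ with mass $\rho_f$. This proves \eqref{eq:lowT}.

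Fix $\beta$ so large that \eqref{eq:sign} holds with $\rho_{\gamma_\beta}$ in place of $\varrho_W$. Set
\[
W'(x)=\beta W(\sqrt\beta\,x),\qquad H'=H_0+W',\qquad\gamma_0=f(H')\one(H'>0)-f(H_0).
\]
Then $\gamma_0$ is conjugate to $\gamma_\beta$ by a dilation, so it has a Schwartz kernel and $\rho_{\gamma_0}(x)=\beta^{d/2}\rho_{\gamma_\beta}(\sqrt\beta\,x)$. Hence $\widehat w=\widehat{W'}/\widehat\rho_{\gamma_0}$, extended by zero, is a nonnegative radial function in $C_c^\infty$. By construction, $w\star\rho_{\gamma_0}=W'\ne0$, $0\le f+\gamma_0\le f(0)$, and $f+\gamma_0$ commutes with $H'$. Thus $\gamma_0$ is a stationary solution of \eqref{Hartree}.\qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 2 (1975), 151--218.
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions, \emph{Comm. Pure Appl. Math.} 71 (2018), 537--576.
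\bibitem{BHS} A. Borie, S. Hadama and J. Sabin, Scattering for the positive density Hartree equation, arXiv:2504.19552.
\bibitem{CHP} T. Chen, Y. Hong and N. Pavlovi\'c, On the scattering problem for infinitely many fermions in dimensions $d\ge3$ at positive temperature, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018), 393--416.
\bibitem{CdS} C. Collot and A.-S. de Suzzoni, Stability of equilibria for a Hartree equation for random fields, \emph{J. Math. Pures Appl.} 137 (2020), 70--100.
\bibitem{Cook} J. M. Cook, Convergence to the M{\o}ller wave-matrix, \emph{J. Math. and Phys.} 36 (1957), 82--87.
\bibitem{EW} V. Enss and R. Weder, The geometrical approach to multidimensional inverse scattering, \emph{J. Math. Phys.} 36 (1995), 3902--3921.
\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb and R. Seiringer, A positive density analogue of the Lieb--Thirring inequality, \emph{Duke Math. J.} 162 (2013), 435--495.
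\bibitem{GLS} G. Gripenberg, S.-O. Londen and O. Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.
\bibitem{Ha} S. Hadama, Asymptotic stability of a wide class of stationary solutions for the Hartree and Schr\"odinger equations for infinitely many particles, \emph{Ann. H. Lebesgue} 8 (2025), 181--218.
\bibitem{KT} H. Koch and D. Tataru, Carleman estimates and absence of embedded eigenvalues, \emph{Comm. Math. Phys.} 267 (2006), 419--449.
\bibitem{LS1} M. Lewin and J. Sabin, The Hartree equation for infinitely many particles. I. Well-posedness theory, \emph{Comm. Math. Phys.} 334 (2015), 117--170.
\bibitem{LS2} M. Lewin and J. Sabin, The Hartree equation for infinitely many particles. II. Dispersion and scattering in 2D, \emph{Anal. PDE} 7 (2014), 1339--1363.
\bibitem{NY} T. T. Nguyen and C. You, Asymptotic stability of Hartree--Fock homogeneous equilibria in $\RR^d$, arXiv:2604.18952.
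\bibitem{Sm} M. Smith, Phase mixing for the Hartree equation and Landau damping in the semiclassical limit, arXiv:2412.14842.
\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007), 1--53.
\bibitem{We} R. Weder, Inverse scattering for $N$-body systems with time-dependent potentials, in \emph{Inverse Problems of Wave Propagation and Diffraction}, Lecture Notes in Physics 486, Springer, 1997.
\bibitem{You} C. You, Phase mixing estimates for the nonlinear Hartree equation of infinite rank, arXiv:2408.15972.
\end{thebibliography}
\end{document}
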